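\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\mathbb{R}^n}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}[2]{\|#1\,|\,#2\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Changes of variables in function spaces]{The changes of variables which preserve Sobolev and Triebel--Lizorkin spaces of higher smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

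\begin{abstract}
By theorems of Triebel and Scharf, sufficiently smooth diffeomorphisms preserve the spaces $F^s_{p,q}(\re)$. For Sobolev spaces, Maz'ya and Shaposhnikova showed that it is enough that the Jacobian matrix of a bi-Lipschitz map is a pointwise multiplier of order $s-1$.

We characterize the bi-Lipschitz maps which act boundedly on $F^s_{p,q}(\re)$ by conditions on cubes, for all $s>1$ and $1<p,q<\infty$. If $sp\neq n$, this determines all homeomorphisms which preserve the space. The multiplier condition turns out to be necessary if $s>1+\frac{n-1}{p}$, and in no other case.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with the following question: for which homeomorphisms $\varphi$ of $\re$ is
\begin{align*}
 D_\varphi: u\mapsto u\circ\varphi
\end{align*}
an isomorphism of $F^s_{p,q}(\re)$? We treat $s>1$ and $1<p,q<\infty$. This includes the Sobolev spaces $W^k_p=F^k_{p,2}$ with $k\geq2$, as well as the Bessel potential spaces and Slobodeckij spaces of order $s>1$.

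For low smoothness the answer is geometric. The spaces $W^1_p$ are preserved exactly by the bi-Lipschitz maps if $p\neq n$; for $p=n$ quasiconformal maps enter, see Gol'dshtein and Reshetnyak \cite{GR}. For $0<s<1$ see Vodop'yanov \cite{Vod}, Bourdaud and Sickel \cite{BS}, and Hencl and Koskela \cite{HK}.

For $s>1$ the map must have additional smoothness. Triebel's key theorem \cite[4.3]{Tri92} gives a sufficient condition in terms of $C^k$. Scharf \cite{Sch} used non-smooth atoms to lower it, in our range of parameters, to H\"older regularity of order $\rho>s$. Maz'ya and Shaposhnikova \cite[9.4]{MS} introduced, for Sobolev and Slobodeckij spaces, the much larger class of bi-Lipschitz maps with
\begin{align}\label{mult}
 \partial_i\varphi_k \text{ is a pointwise multiplier of } F^{s-1}_{p,q}(\re)\quad\text{for all } i,k.
\end{align}
For bi-Lipschitz maps with Triebel--Lizorkin regularity see Prats \cite{Pra}. Necessary and sufficient conditions on the real line with $s>1+\frac1p$, also for non-injective maps, are due to Ikeda, Ishikawa and Taniguchi \cite{IIT}. If $s>1+\frac np$, then $F^{s-1}_{p,q}$ is an algebra, and \eqref{mult} is seen to be necessary by composing with cut-off coordinate functions. We know of no earlier characterization for $1<s\leq1+\frac np$.

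The space $W^2_p$ shows what has to be done. There the only critical term of $\nabla^2(u\circ\varphi)$ is $\sum_k(\partial_ku\circ\varphi)\nabla^2\varphi_k$. So one has to decide whether an inequality
\begin{align}\label{TI}
 \nn{B\nabla u}{L_p(\re)}\leq C\,\nn{u}{F^s_{p,q}(\re)},\qquad u\in C_0^\infty(\re),
\end{align}
holds with a certain matrix weight $B$. Condition \eqref{mult} amounts to the same inequality for arbitrary vector fields in place of gradients. For general $s$ we define $B=B_\varphi$ by $|B(\varphi(x))e|\sim\sD^s(e\cdot\varphi)(x)$, where $\sD^s$ is the usual fractional derivative built from oscillations. Our main result is the following, see Theorem \ref{Main}.

\medskip
\textit{Let $\varphi$ be bi-Lipschitz and $p\leq2$. Then $D_\varphi$ is bounded on $F^s_{p,q}(\re)$ if and only if
\begin{align*}
 \int_P|B|^p\leq C\,\ell(P)^{n-(s-1)p}\qquad\text{and}\qquad \nn{\dv(Bg)}{F^{-s}_{p',q'}}\leq C\,\nn{g}{L_{p'}}
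\end{align*}
for all cubes $P$ with side length $\ell(P)\leq3$ and all fields $g=1_P|BA|^{p-2}Be\in L_{p'}$ with a constant matrix $A$ and a constant vector $e$. For $p>2$ the same is true with the quadratic versions of both conditions. If $sp\neq n$, a homeomorphism $\varphi$ preserves $F^s_{p,q}(\re)$ if and only if it is bi-Lipschitz and these conditions hold for $\varphi$ and $\varphi^{-1}$.}
\medskip

We also settle the role of \eqref{mult}, see Theorem \ref{Sharp}.

\medskip
\textit{If $s>1+\frac{n-1}p$, then a homeomorphism preserves $F^s_{p,q}(\re)$ if and only if it is bi-Lipschitz and satisfies \eqref{mult}. If $1<s\leq1+\frac{n-1}p$, then there is a bi-Lipschitz $C^1$-map which preserves $F^s_{p,q}(\re)$ and violates \eqref{mult}.}
\medskip

Thus the maps of Maz'ya and Shaposhnikova are exactly the coordinate changes of $W^k_p(\R^2)$ for all $k\geq2$ and $1<p<\infty$, whereas $W^2_2(\R^3)$ has more.

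Section 1 collects the tools. In Section 2 we characterize \eqref{TI}. The scalar model for this is the theorem of Kerman and Sawyer \cite{KS}, but our operator is not positive. The main step is an $L_p$-version of the Carleson embedding theorem with arbitrary matrix weights, which Culiuc and Treil \cite{CT} proved for $p=2$. Section 3 contains the two theorems stated above.

\section{Preliminaries}

All functions are real-valued. Throughout,
\begin{align*}
 1<p,q<\infty,\qquad s>1,\qquad X=F^s_{p,q}(\re),\qquad \sigma=s-1,\qquad d=n-\sigma p.
\end{align*}
Note that $s>1+\frac{n-1}p$ means $d<1$. We write $\|\cdot\|_p$ for the norms of $L_p(\re)$ and $\ell_p$, $|A|$ for the Hilbert--Schmidt norm of a matrix, $\langle g\rangle_Q$ for the mean of $g$ over $Q$, and $\cM$ for the maximal operator over cubes. By $\cD$ we denote the dyadic cubes with $\ell(Q)\leq1$, and by $\cD(P)$ the cubes obtained from a cube $P$ by repeated bisection. The constants in $\lesssim$ and $\sim$ may depend on $n,s,p,q$, on the constants in the hypotheses and on the map $\varphi$ under consideration.

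\subsection{Triebel--Lizorkin spaces and atoms}
Let $\Delta_j$, $j\geq0$, be the Littlewood--Paley operators and $S_j=\sum_{i\leq j}\Delta_i$. We put
\begin{align*}
 \nn{f}{F^t_{p,q}}=\Big\|\Big(\sum_j|2^{jt}\Delta_jf|^q\Big)^{1/q}\Big\|_p,\qquad
 \nn{\lambda}{f^t_{p,q}}=\Big\|\Big(\sum_{Q\in\cD}|\ell(Q)^{-t}\lambda_Q1_Q|^q\Big)^{1/q}\Big\|_p .
\end{align*}
In particular $\nn{\lambda}{f^\sigma_{p,p}}^p=\sum\ell(Q)^d|\lambda_Q|^p$. Recall that $C_0^\infty$ is dense in $X$, that $X'=F^{-s}_{p',q'}$ and that $X\hookrightarrow W^1_p\cap B^s_{p,\infty}$.

Fix $N\geq3$. An \emph{atom} for $Q$ is a function $a_Q\in C_0^\infty(NQ)$ with $|D^\alpha a_Q|\leq\ell(Q)^{-|\alpha|}$ for $|\alpha|\leq s+1$. We use the following facts for $0<t\leq s$, see \cite{FJ,RS,Tri92}.
\begin{itemize}
\item[(F1)] $\nn{\sum\lambda_Qa_Q}{F^t_{p,q}}\leq C_N\nn{\lambda}{f^t_{p,q}}$. Every $f\in F^t_{p,q}$ is a norm convergent sum of this type with $N=3$ and $\nn{\lambda}{f^t_{p,q}}\lesssim\nn{f}{F^t_{p,q}}$.
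\item[(F2)] The numbers $\lambda_Q=\sup_Q|\Delta_jf|$, where $\ell(Q)=2^{-j}$, satisfy $\nn{\lambda}{f^t_{p,q}}\lesssim\nn{f}{F^t_{p,q}}$.
\item[(F3)] If $f_j$ has spectrum in $\{|\xi|\leq2^{j+2}\}$, then $\nn{\sum f_j}{F^t_{p,q}}\lesssim\|(\sum|2^{jt}f_j|^q)^{1/q}\|_p$.
\end{itemize}

\subsection{Oscillations}
Let $U_j(x)$ be the ball with centre $x$ and radius $2^{-j}$.

\begin{Definition}
Let $t>0$ and let $M\geq1$ be an integer with $M+1>t$. We put
\begin{align*}
 o_j(f,x)=\min_\pi\,2^{jn}\int_{U_j(x)}|f-\pi|,\qquad \sD^tf(x)=\Big(\sum_{j\geq0}\big(2^{jt}o_j(f,x)\big)^q\Big)^{1/q}.
\end{align*}
Here $\pi$ runs through the polynomials of degree at most $M$ if $j\geq1$, and through the constants if $j\leq0$. For vector-valued $f$ we sum over the components.
\end{Definition}

By \cite[3.5.1]{Tri92}, a function $f\in L_p$ belongs to $F^t_{p,q}$ if and only if $\sD^tf\in L_p$, and
\begin{align}\label{osc}
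 \nn{f}{F^t_{p,q}}\sim\|f\|_p+\|\sD^tf\|_p.
\end{align}
Fix $x$ and $c\geq1$, and let $\pi_j$ be the minimizing polynomials. All norms on the polynomials of degree at most $M$ are equivalent, so $|\nabla^k(\pi_j-\pi_{j-1})|\lesssim2^{jk}o_{j-1}$ on $cU_j(x)$. Summation gives
\begin{align}\label{tel1}
 \sup_{cU_j(x)}|\nabla^k\pi_j|\lesssim\sum_{0\leq i<j}2^{ik}o_i(f,x),\qquad k\geq1.
\end{align}
Apply this with a degree larger than $M$ and $k=M+1$, and replace $\pi_j$ by its Taylor polynomial of degree $M$. It follows that different choices of $M$ lead to pointwise comparable functions $\sD^tf$.

If $f$ is smooth and $k\in\{0,1\}$, then $\nabla^k\pi_j(x)\to\nabla^kf(x)$. Summing the differences from $j$ to $\infty$ and using \eqref{tel1} for $k+1$, we get
\begin{align}\label{tel2}
 \sup_{cU_j(x)}|\nabla^k\pi_j-\nabla^kf(x)|\lesssim\sum_{i\geq j}2^{ik}o_i(f,x)+\sup_{i\geq0}2^{ik}o_i(f,x).
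\end{align}

\subsection{Principal cubes and trace measures}
Let $0\leq g\in L_p$. The family $\cF$ of \emph{principal cubes} of $g$ contains the cubes of $\cD$ with side length $1$. With each $F$ it contains the \emph{successors} of $F$, that is, the maximal dyadic $F'\subset F$ with $\langle g\rangle_{F'}>2\langle g\rangle_F$. One may also start from a single cube $P$ and work in $\cD(P)$.

The sets $E_F=F\setminus\bigcup F'$ are disjoint and $|E_F|\geq|F|/2$. Let $F(Q)$ be the smallest principal cube containing $Q$. By construction and by the maximal theorem,
\begin{align}\label{princ}
 \langle g\rangle_Q\leq2\langle g\rangle_{F(Q)},\qquad\sum_F|F|\langle g\rangle_F^p\lesssim\|g\|_p^p.
\end{align}
The next two lemmas are known in essence, see \cite{HHL} and \cite{HW,KS}.

\begin{Lemma}\label{Sparse}
Let $\lambda^F$ be the restriction of a sequence $\lambda$ to $\{Q:F(Q)=F\}$. Then $\nn{\lambda}{f^t_{p,q}}^p\sim\sum_F\nn{\lambda^F}{f^t_{p,q}}^p$.
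\end{Lemma}
\begin{proof}
The function $g_F=(\sum_{F(Q)=F}|\ell(Q)^{-t}\lambda_Q1_Q|^q)^{1/q}$ is supported in $F$ and constant on each successor $F'$. The sets $H_F=E_F\cup\bigcup E_{F'}$ have overlap at most $2$. From $\int g_F^p\leq2\int_{H_F}g_F^p$ we get $\sum\|g_F\|_p^p\lesssim\|\sup g_F\|_p^p$. From $\int g_Fk\leq2\int_{H_F}g_F\,\cM k$ for $0\leq k\in L_{p'}$ we get $\|\sum g_F\|_p^p\lesssim\sum\|g_F\|_p^p$ by duality.
\end{proof}

\begin{Definition}
Let $\nu$ be a measure, $\theta_Q=\nu(Q)\ell(Q)^{-d}$ and $a\in\{1,2,\infty\}$. We say that $\nu$ satisfies $(H_a)$ if it is locally finite and, for all $Q\in\cD$,
\begin{align*}
 \theta_Q\leq C\quad\text{in case }a\geq p,\qquad\quad\sum_{R\in\cD(Q)}\nu(R)\,\theta_R^{\frac a{p-a}}\leq C\nu(Q)\quad\text{in case }a<p.
\end{align*}
\end{Definition}
Each of these conditions implies $(H_\infty)$.

\begin{Lemma}\label{Hardy}
Condition $(H_a)$ is equivalent to
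\begin{align}\label{Ha}
 \Big\|\Big(\sum_{R\in\cD}|\lambda_R1_R|^a\Big)^{1/a}\,\Big|\,L_p(\nu)\Big\|\lesssim\nn{\lambda}{f^\sigma_{p,q}}.
\end{align}
Here $1_R$ may be replaced by $1_{3R}$, and $(H_a)$ passes to bi-Lipschitz images of $\nu$.
\end{Lemma}
\begin{proof}
Take the principal cubes of $g=\sup_R\ell(R)^{-\sigma}|\lambda_R|1_R$ and put $\Lambda_F=\ell(F)^\sigma\langle g\rangle_F$. Then $|\lambda_R|\leq2(\ell(R)/\ell(F))^\sigma\Lambda_F$ for $F=F(R)$. With \eqref{princ} this gives
\begin{align}\label{wolff}
 \Big(\sum_R|\lambda_R1_R|^a\Big)^{1/a}\lesssim\Big(\sum_F|\Lambda_F1_F|^a\Big)^{1/a},\qquad\sum_F\ell(F)^d\Lambda_F^p\lesssim\nn{\lambda}{f^\sigma_{p,\infty}}^p.
\end{align}
By Lemma \ref{Sparse}, the validity of \eqref{Ha} is therefore independent of $q$, and we take $q=p$. For $a\geq p$ the equivalence is then obvious. For $a<p$ put $r=p/(p-a)$. By duality, \eqref{Ha} says that
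\begin{align*}
 \sum_R\ell(R)^{-d(r-1)}\Big|\int_Rh\,d\nu\Big|^r\lesssim\int|h|^r\,d\nu .
\end{align*}
By the dyadic Carleson embedding theorem this is equivalent to $(H_a)$. For the last assertions, cover $3R$, or a bi-Lipschitz image of $R$, by boundedly many dyadic cubes of side length $\ell(R)$.
\end{proof}

Fix $i_0$ with $2^{i_0}\geq1+\sqrt n$, and let $\ell(R)=2^{-i}$. Then $\sup_Ro_i(f,\cdot)\lesssim\inf_Ro_{i-i_0}(f,\cdot)$ if $i\geq i_0$, and $\sup_Ro_i(f,\cdot)\lesssim\inf_R\cM f$ for all $i$. So \eqref{osc} and \eqref{Ha} show that $(H_\infty)$ implies
\begin{align}\label{max}
 \big\|\sup_{i\geq0}2^{ik}o_i(f,\cdot)\,\big|\,L_p(\nu)\big\|\lesssim\nn{f}{F^{\sigma+k}_{p,q}},\qquad k\in\{0,1\}.
\end{align}

\section{Trace inequalities for the gradient}

\subsection{Matrix weights and test fields}
\begin{Definition}\label{Test}
A \emph{matrix weight} is a measurable function $B$ on $\re$ with values in the symmetric positive definite $n\times n$ matrices such that $\nu_B=|B|^p\,dy$ is locally finite. A \emph{test field} on a cube $P$ with $\ell(P)\leq3$ is a function
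\begin{align*}
 g=1_P\,|BA|^{p-2}Be\in L_{p'},
\end{align*}
where $e\in\re$ and $A\neq0$ is a constant matrix with $n$ rows. We say that $B$ satisfies $(T)$ if
\begin{align*}
 \nn{\dv(Bg)}{X'}&\leq C\|g\|_{p'}&&\text{in case }p\leq2,\\
 \mathbb E\,\Big\|\sum_i\pm\dv(Bg_i)\,\Big|\,X'\Big\|&\leq C\Big\|\Big(\sum_i|g_i|^2\Big)^{1/2}\Big\|_{p'}&&\text{in case }p>2,
\end{align*}
for all test fields $g$, respectively all finite families of test fields $g_i$. Here $\mathbb E$ is the average over all choices of signs.
\end{Definition}

\begin{Remark}
Since $|BA|$ depends only on $AA^T$, square matrices suffice. So the test fields form a family with finitely many parameters. Quadratic testing conditions in $L_p$ go back to Vuorinen \cite{Vuo}.
\end{Remark}

\subsection{H\"older atoms}
The cubes $3Q$, $Q\in\cD$, fall into $3^n$ classes, each of the form $\bigcup\cD(P_0)$, where $P_0$ runs through a tiling of $\re$ by cubes of side length $3$; see \cite{LN}. In the next lemma we merge smooth atoms into larger pieces whose gradients obey only H\"older estimates, like the atoms in \cite{Sch}. Then we expand them into martingale differences adapted to the measure, as in \cite{NTV}.

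\begin{Lemma}\label{Atoms}
Let $\nu$ satisfy $(H_2)$ and be positive on cubes. Let $u=\sum\lambda_Qa_Q$ be a finite sum of atoms with $N=3$. Then $u$ is a finite sum $\sum_Fx_Fb_F$ over distinct cubes $F\in\cD$, where $b_F\in C_0^\infty(3F)$ and $\|x\|_p\lesssim\nn{\lambda}{f^s_{p,q}}$, such that for all sequences $c$
\begin{align}\label{split}
 \Big\|\sum_Fc_Fb_F\,\Big|\,X\Big\|+\Big\|\sum_Fc_F(\nabla b_F-\xi_F1_{3F})\,\Big|\,L_p(\nu)\Big\|\lesssim\|c\|_p,\qquad\xi_F=\frac1{\nu(3F)}\int\nabla b_F\,d\nu.
\end{align}
\end{Lemma}
\begin{proof}
Take the principal cubes of $g=\sup_Q\ell(Q)^{-s}|\lambda_Q|1_Q$. Whenever $\lambda^F\neq0$, put
\begin{align*}
 x_F=|F|^{1/p}\langle g\rangle_F+\nn{\lambda^F}{f^s_{p,q}},\qquad b_F=x_F^{-1}\sum_{F(Q)=F}\lambda_Qa_Q.
\end{align*}
The bounds for $\|x\|_p$ and for the first term in \eqref{split} follow from \eqref{princ}, Lemma \ref{Sparse} and (F1).

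If $F(Q)=F$, then $|\lambda_Q|\leq2\ell(Q)^s|F|^{-1/p}x_F$. Fix $0<\alpha<\min(\sigma,1)$. Summing over the generations below $F$, we obtain
\begin{align*}
 |\nabla b_F(y)-\nabla b_F(z)|\lesssim\ell(F)^{-d/p}\sum_{k\geq0}2^{-k\sigma}\min\Big(1,\frac{2^k|y-z|}{\ell(F)}\Big)\lesssim\ell(F)^{-d/p}\Big(\frac{|y-z|}{\ell(F)}\Big)^\alpha.
\end{align*}
We may assume that all cubes $3F$ lie in one class. Let $\mathbb E_j$ be the conditional expectation, with respect to $\nu$, on the cubes of this class with side length $3\cdot2^{-j}$. If $\ell(F)=2^{-j}$, then
\begin{align*}
 \nabla b_F-\xi_F1_{3F}=\sum_{k\geq0}\delta_{F,k},\qquad\delta_{F,k}=(\mathbb E_{j+k+1}-\mathbb E_{j+k})\nabla b_F,\qquad|\delta_{F,k}|\lesssim2^{-k\alpha}\ell(F)^{-d/p}1_{3F}.
\end{align*}
For fixed $k$, Burkholder's square function inequality and \eqref{Ha} with $a=2$, $q=p$ give $\nn{\sum_Fc_F\delta_{F,k}}{L_p(\nu)}\lesssim2^{-k\alpha}\|c\|_p$. It remains to sum over $k$.
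\end{proof}

\subsection{A Carleson embedding theorem with matrix weights}
We quote two results. The first is the rank one case of the main theorem of Culiuc and Treil \cite{CT}, in dual form. The second is Maurey's factorization theorem \cite{Mau} in finite dimensions.
\begin{itemize}
\item[(CT)] Let $W$ be an integrable positive semidefinite $n\times n$ matrix function on a cube $P$, let $W(R)=\int_RW$, and let $\eta_R\in\re$. Suppose that $\sum_{R\in\cD(Q)}(\eta_R\cdot W(R)e)^2\leq e\cdot W(Q)e$ for all $Q\in\cD(P)$ and $e\in\re$. Then $f=\sum c_R\eta_R1_R$ satisfies $\int_Pf\cdot Wf\leq C(n)\sum c_R^2$.
\item[(M)] Let $1<r<2$ and $\frac1r=\frac12+\frac1\tau$. Let $(x_i)$ be any family in $\R^N$ with $\|(\sum|\alpha_ix_i|^2)^{1/2}\|_r\leq\|\alpha\|_2$ for all finitely supported $\alpha$, the operations being coordinatewise. Then there is $h\in(0,\infty)^N$ with $\|h\|_\tau\leq2$ and $\|x_i/h\|_2\leq1$ for all $i$.
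\end{itemize}

\begin{Theorem}\label{Carleson}
Let $B$ be a matrix weight, $\ell(P_0)\leq3$, and let $\xi_R\in\re$, $R\in\cD(P_0)$, vanish for all but finitely many $R$. Define $T:\ell_p\to L_p$ by
\begin{align*}
 Tc=B\sum_Rc_R\xi_R1_R,\qquad\text{so that}\qquad(T^*g)_R=\xi_R\cdot\int_RBg.
\end{align*}
Suppose that $\|T^*g\|_{p'}\leq\|g\|_{p'}$ for all test fields on cubes of $\cD(P_0)$. If $p>2$, suppose moreover that $\|(\sum|T^*g_i|^2)^{1/2}\|_{p'}\leq\|(\sum|g_i|^2)^{1/2}\|_{p'}$ for finite families of such fields. Then $\|T\|\leq C(n,p)$.
\end{Theorem}
\begin{proof}
For $p=2$ this is (CT) with $W=B^2$. Let $p\neq2$ and $K=\|T\|^p$, which is finite. In this proof the constants in $\lesssim$ depend only on $n$ and $p$. Terms in braces $\{\dots\}$ are present only if $p>2$. The test field $1_R|B\xi_R|^{p-2}B\xi_R$ shows that
\begin{align}\label{single}
 \int_R|B\xi_R|^p\leq1.
\end{align}

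\emph{Step 1: a weighted $L_2$-estimate for $p>2$.} We claim that for $P\in\cD(P_0)$, $e_0\in\re$ and $c$ supported in $\cD(P)$,
\begin{align}\label{Q}
 \int_P|Be_0|^{p-2}|Tc|^2\lesssim\Big(\int_P|Be_0|^p\Big)^{1-2/p}\|c\|_p^2.
\end{align}
Normalize $\int_P|Be_0|^p=1$. Put $w=|Be_0|^{p-2}$, $W=wB^2$ and $\frac1\tau=\frac12-\frac1p$. For test fields $g_i=1_{Q_i}wBe_i$ with $Q_i\in\cD(P)$, H\"older's inequality gives
\begin{align*}
 \Big\|\Big(\sum|g_i|^2\Big)^{1/2}\Big\|_{p'}^2\leq\sum e_i\cdot W(Q_i)e_i.
\end{align*}
By (M) there is $h>0$ with $\|h\|_\tau\leq2$ and $\|T^*(1_QwBe)/h\|_2^2\leq e\cdot W(Q)e$ for all $Q\in\cD(P)$ and all $e$. So (CT) applies with $\eta_R=\xi_R/h_R$. It bounds the left side of \eqref{Q} by $C\sum h_R^2c_R^2\lesssim\|c\|_p^2$.

\emph{Step 2: energies.} Let $A$ be an $n\times k$ matrix, $k\geq0$, and $v=|BA|$, with $v=0$ if $k=0$. For $f\in\re$ put
\begin{align*}
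 \Psi_A(f)=(v^2+|f|^2)^{p/2}-v^p\sim(v+|f|)^{p-2}|f|^2\quad\text{if }p<2,\qquad\Psi_A(f)=|f|^p\quad\text{if }p>2.
\end{align*}
The dependence on the point $y$ is suppressed. This is a convex increasing function of $|f|$, and
\begin{align*}
 \Psi_A(f)\leq|f|^p,\qquad\Psi_A(f+h)\lesssim\Psi_A(f)+\Psi_A(h),\qquad\Psi_A(tf)\gtrsim\min(t^2,|t|^p)\Psi_A(f).
\end{align*}
For $e\in\re$ let $A'=(A,e)$ be the matrix with the additional column $e$. Put $g=|BA'|^{p-2}Be$ if $p<2$ and $g=|Be|^{p-2}Be$ if $p>2$, with $g=0$ if $e=0$. Then
\begin{align}\label{taylor}
 \Psi_A(Be+h)\leq\Psi_A(Be)+p\,g\cdot h+C\Psi_{A'}(h)+\{C|Be|^{p-2}|h|^2\},\qquad|g|^{p'}\lesssim\Psi_A(Be).
\end{align}
The first inequality is the standard estimate $|z+h|^p\leq|z|^p+p|z|^{p-2}z\cdot h+C(|z|+|h|)^{p-2}|h|^2$; for $p<2$ it is applied in $\R^{n+1}$ at $z=(v,Be)$. The second is an identity for $p>2$, and for $p<2$ it follows from $p'>2$ and $|Be|\leq|BA'|$.

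Next, let $|z|\leq\delta v$ with $\delta\lesssim1$. Distinguishing $|f|\geq2\delta v$ from $|f|<2\delta v$, we find
\begin{align}\label{discard}
 \Psi_A(f)\lesssim\Psi_A(f+z)+\begin{cases}\delta^{2-p}|f|^p,&p<2,\\ v^{p-2}|f|^2,&p>2.\end{cases}
\end{align}

For a cube $R$ define
\begin{align*}
 m_R(e)=\min_{a\in\R^k}\int_R\Psi_A(B(e+Aa)),\qquad\kappa_R(A)=\min_{|a|=1}\int_R\Psi_A(BAa),
\end{align*}
with $\kappa_R(A)=\infty$ if $k=0$. For every $\gamma>0$ we have
\begin{align}\label{kappa}
 \min\big(m_R(e),\kappa_R(A)\big)\leq C_\gamma\,\kappa_R(A')+\gamma\int_R\Psi_A(Be).
\end{align}
Indeed, let the unit vector $(a,t)\in\R^k\times\R$ attain $\kappa_R(A')$. Put $h=B(Aa+te)$ and let $0<\vartheta<\frac12$. If $|t|\geq\vartheta$, then $m_R(e)\leq C_\vartheta\int_R\Psi_A(h)$. Otherwise $|a|\geq\frac12$, and $\kappa_R(A)\leq C\int_R\Psi_A(h)+C\vartheta\int_R\Psi_A(Be)$. Fix $\vartheta$ with $C\vartheta\leq\gamma/2$. For $0<\gamma'<1$, distinguishing $|h|\leq\gamma'|Be|$ from $|h|>\gamma'|Be|$ gives
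\begin{align*}
 \Psi_A(h)\leq C_{\gamma'}\Psi_{A'}(h)+\gamma'\Psi_A(Be).
\end{align*}
With $\gamma'$ small, \eqref{kappa} follows.

\emph{Step 3: the inductive statement.} Fix a sequence $c$. Let $\eps=1$ if $p>2$. If $p<2$, then $\eps\in(0,1)$ will be chosen at the end. Put
\begin{align*}
 \Gamma=1+(K/\eps)^{1/p'}+\eps^{1-p/2}K\quad\text{if }p<2,\qquad\Gamma=1+K^{1/p'}\quad\text{if }p>2.
\end{align*}
For a set $I$ of cubes write $[I]=\sum_{R\in I}|c_R|^p$ and $T_I=T(c1_I)$. A \emph{tree} with top $P\in\cD(P_0)$ is a finite set $\cS\subset\cD(P)$ which contains $P$ and, with each $R$, all cubes between $R$ and $P$. We put
\begin{align*}
 \cS^\circ=\cS\setminus\{P\},\qquad z_R=\sum_{Q\in\cS^\circ,\ Q\supseteq R}c_Q\xi_Q,
\end{align*}
and call $\cS$ \emph{$A$-small} if $\int_R|Bz_R|^p\leq\eps\kappa_R(A)$ for all $R\in\cS$. If $p>2$, let
\begin{align*}
 \cQ_A(\cS)=\max_{|\omega_R|\leq1}\int|BA|^{p-2}\,|T(\omega c1_{\cS^\circ})|^2.
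\end{align*}
We prove by downward induction on $k=n+1,\dots,0$ that for all $n\times k$ matrices $A$ and all $A$-small trees,
\begin{align}\label{claim}
 \int\Psi_A(T_{\cS^\circ})\lesssim\Gamma\,[\cS^\circ]+\{\cQ_A(\cS)\}.
\end{align}
If $k=n+1$, then $A$ has a kernel. So $\kappa_R(A)=0$, all $z_R$ vanish, and $T_{\cS^\circ}=0$. Now let $k\leq n$, assume \eqref{claim} for $k+1$, and let $\cS$ be $A$-small.

\emph{Step 4: stopping cubes.} For $F\in\cS$ let $a_F$ attain $m_F:=m_F(z_F)$, with $a_F=0$ if $z_F=0$. Put $e_F=z_F+Aa_F$ and $A_F=(A,e_F)$. Smallness gives $m_F\leq\eps\kappa_F(A)$ and $\int_F\Psi_A(BAa_F)\lesssim\eps\kappa_F(A)$. Since $\kappa_F(A)=0$ forces $z_F=0$, we conclude that
\begin{align}\label{aF}
 |a_F|\lesssim\eps^{1/2}.
\end{align}
The top $P$ is the first stopping cube. The successors of a stopping cube $F$ are the maximal $F'\in\cS$, $F'\subsetneq F$, with
\begin{align}\label{stop}
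 \int_{F'}|B(z_{F'}-z_F)|^p>\eps\,\kappa_{F'}(A_F).
\end{align}
They are stopping cubes in turn. The cubes of $\cS$ which lie in $F$ but in no successor form an $A_F$-small tree $\cS_F$. Let $I_F$ consist of $\cS_F^\circ$ and the successors of $F$, and let $h_F=T_{I_F}$. The sets $I_F$ partition $\cS^\circ$, and the sets $E_F=F\setminus\bigcup F'$ partition $P$. Moreover,
\begin{align*}
 h_F=B(z_{F'}-z_F)\ \text{ on }F',\qquad T_{\cS^\circ}=Bz_F+h_F\ \text{ on }E_F,\qquad\|h_F\|_p^p\leq K[I_F].
\end{align*}
For a successor $F'$ we have both $m_{F'}\leq\kappa_{F'}(A)$ and $m_{F'}\lesssim m_{F'}(e_F)+\int_{F'}|h_F|^p$. By \eqref{kappa} with a small $\gamma=\gamma(n,p)$ and by \eqref{stop},
\begin{align*}
 m_{F'}\leq C\eps^{-1}\int_{F'}|h_F|^p+\frac12\int_{F'}\Psi_A(Be_F).
\end{align*}
Now $\int_F\Psi_A(Be_F)=m_F$ and $m_P=0$. So summation over all stopping cubes gives
\begin{align}\label{pack}
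 \sum_Fm_F\lesssim\eps^{-1}K\,[\cS^\circ].
\end{align}

\emph{Step 5: the inductive step.} We have $Be_F+h_F=B(z_{F'}+Aa_F)$ on $F'$, and $Be_F+h_F=T_{\cS^\circ}+BAa_F$ on $E_F$. Let $g_F$ be the test field on $F$ which belongs to $e=e_F$ in \eqref{taylor}. Integrating \eqref{taylor} over $F$, we obtain
\begin{align*}
 \sum_{F'}m_{F'}+\int_{E_F}\Psi_A(T_{\cS^\circ}+BAa_F)\leq m_F+p\int g_F\cdot h_F+C\int\Psi_{A_F}(h_F)+\Big\{C\int|Be_F|^{p-2}|h_F|^2\Big\}.
\end{align*}
By the hypothesis, $|\int g_F\cdot h_F|\leq\|T^*g_F\|_{p'}[I_F]^{1/p}\lesssim m_F^{1/p'}[I_F]^{1/p}$. By \eqref{Q}, the term in braces is $\lesssim m_F^{1-2/p}[I_F]^{2/p}$. Since $h_F=T_{\cS_F^\circ}+\sum_{F'}c_{F'}B\xi_{F'}1_{F'}$, \eqref{single} and the induction hypothesis yield
\begin{align*}
 \int\Psi_{A_F}(h_F)\lesssim\Gamma\,[I_F]+\{\cQ_{A_F}(\cS_F)\}.
\end{align*}
If $p>2$, then $\cQ_{A_F}(\cS_F)\lesssim\cQ_A(\cS_F)+m_F^{1-2/p}[I_F]^{2/p}$ by \eqref{Q}. Also $\sum_F\cQ_A(\cS_F)\leq\cQ_A(\cS)$, as one sees by attaching independent random signs to the disjoint sets $\cS_F^\circ$.

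We sum over $F$. The terms $m_{F'}$ on the left cancel the terms $m_F$ on the right. H\"older's inequality and \eqref{pack} give
\begin{align*}
 \sum_F\int_{E_F}\Psi_A(T_{\cS^\circ}+BAa_F)\lesssim\Gamma\,[\cS^\circ]+\{\cQ_A(\cS)\},
\end{align*}
where for $p>2$ we used $K^{1-2/p}\leq\Gamma$. By \eqref{aF} we may apply \eqref{discard} on $E_F$ with $z=BAa_F$ and $\delta=C\eps^{1/2}$. The additional term integrates to at most $C\eps^{1-p/2}K[\cS^\circ]$ if $p<2$, and to at most $\cQ_A(\cS)$ if $p>2$. This proves \eqref{claim}.

\emph{Step 6: conclusion.} For $k=0$ every tree is small, $\Psi_A(f)=|f|^p$ and $\cQ_A=0$. So \eqref{claim}, together with \eqref{single} for $R=P_0$, gives $K\leq C\Gamma$ with $C$ independent of $\eps$. If $p<2$, choose $\eps$ with $C\eps^{1-p/2}\leq\frac12$. In both cases $K\lesssim1+K^{1/p'}$, and hence $K\lesssim1$.
\end{proof}

\subsection{Characterization of the trace inequality}

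\begin{Theorem}\label{Testing}
A matrix weight $B$ satisfies \eqref{TI} if and only if $\nu_B$ satisfies $(H_2)$ and $B$ satisfies $(T)$.
\end{Theorem}
\begin{proof}
Assume \eqref{TI}. By duality $\nn{\dv(Bg)}{X'}\lesssim\|g\|_{p'}$ for all compactly supported $g\in L_{p'}$. This gives $(T)$, by Khintchine's inequality if $p>2$.

Let $y_R$ be the centre of $R$, let $\chi\in C_0^\infty$ be equal to $1$ near $[-\frac12,\frac12]^n$, and put
\begin{align}\label{bump}
 u_R(y)=(y-y_R)_i\,\chi\big((y-y_R)/\ell(R)\big).
\end{align}
Then $u_R$ is $C\ell(R)$ times an atom, and on $R$ its gradient is the $i$-th unit vector. Apply \eqref{TI} to finite sums $\sum\pm\lambda_Ru_R$, average over the signs and sum over $i$. Khintchine's inequality and (F1) give \eqref{Ha} with $a=2$.

Conversely, assume $(H_2)$ and $(T)$. By (F1) and Fatou's lemma it suffices to prove $\|B\nabla u\|_p\lesssim\nn{\lambda}{f^s_{p,q}}$ for finite sums $u=\sum\lambda_Qa_Q$. Apply Lemma \ref{Atoms} with $\nu=\nu_B$ and put
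\begin{align*}
 T_0c=B\sum c_F\nabla b_F,\qquad Tc=B\sum c_F\xi_F1_{3F}.
\end{align*}
By \eqref{split} we have $\|T-T_0\|\lesssim1$ and $\|T_0^*g\|_{p'}\lesssim\nn{\dv(Bg)}{X'}$. Hence
\begin{align*}
 \|T^*g\|_{p'}\lesssim\nn{\dv(Bg)}{X'}+\|g\|_{p'}.
\end{align*}
The operator $T$ is a sum of $3^n$ operators, each of which is an $\ell_p$-direct sum of operators as in Theorem \ref{Carleson}. By $(T)$, and by Khintchine's inequality if $p>2$, these satisfy the hypotheses of that theorem up to a uniform constant. So $\|T_0\|\lesssim1$, and $\|B\nabla u\|_p=\|T_0x\|_p\lesssim\nn{\lambda}{f^s_{p,q}}$.
\end{proof}

If $d<1$, gradients behave no better than arbitrary vector fields. The idea of the proof is that of the monotonicity formula for stationary varifolds \cite{All}: a positive semidefinite matrix measure with small divergence cannot concentrate on a set of dimension less than one.

\begin{Theorem}\label{Mono}
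If $d<1$ and $B$ satisfies \eqref{TI}, then $\nu=\nu_B$ satisfies $(H_1)$.
\end{Theorem}
\begin{proof}
Fix $P\in\cD$. Let $\mu$ be the restriction of $\nu$ to $P$, and put $W=1_P|B|^{p-2}B^2$. Then $\tr W\,dy=d\mu$. By H\"older's inequality and \eqref{TI}, vector fields $Z\in C_0^\infty$ satisfy
\begin{align}\label{var}
 \Big|\int\tr(W\nabla Z)\Big|\lesssim\nu(P)^{1/p'}\nn{Z}{X}.
\end{align}
Let $N\geq\sqrt n$ be a power of $2$, and let $\eta\geq0$ be smooth with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. The field $Z(y)=y(1+|y|^2)^{-1/2}\eta(|y|/N)$ has a symmetric Jacobian matrix, and in the sense of quadratic forms
\begin{align*}
 \nabla Z(y)\geq\Big((1+|y|^2)^{-3/2}\eta(|y|/N)-CN^{-1}1_{\{|y|\leq2N\}}\Big)\mathrm{Id}.
\end{align*}
With $Z_R(y)=\ell(R)Z((y-y_R)/\ell(R))$ we obtain
\begin{align*}
 \mu(R)\leq C_1\int\tr(W\nabla Z_R)+C_1N^{-1}\mu(4NR),
\end{align*}
where $C_1$ is independent of $N$. Call $R$ \emph{good} if $\mu(R)\geq2C_1N^{-1}\mu(4NR)$, and \emph{bad} otherwise. For good cubes, $\mu(R)\leq2C_1\int\tr(W\nabla Z_R)$.

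We consider only the cubes $R\in\cD(P)$ with $\ell(R)\geq2^{-J}$, and have to bound
\begin{align*}
 \cE=\sum_R\mu(R)\theta_R^{p'-1}=\sum_R\ell(R)^d\theta_R^{p'}
\end{align*}
by $C\nu(P)$, uniformly in $J$. Apply \eqref{wolff} in $\cD(P)$ with $a=1$ and $\lambda_R=\theta_R^{p'-1}$; the principal cubes are among the cubes considered. Integration against $\mu$ gives
\begin{align*}
 \cE\lesssim\sum_F\Lambda_F\mu(F)\lesssim\cE^{1/p}\Big(\sum_F\ell(F)^d\theta_F^{p'}\Big)^{1/p'}.
\end{align*}
So $\cE\leq C(\cE_g+\cE_b)$, where $\cE_g$ and $\cE_b$ are the contributions of the good and the bad principal cubes, and $C$ is independent of $N$.

By (F1) and Lemma \ref{Sparse}, the field $\sum_{F\text{ good}}\theta_F^{p'-1}Z_F$ has norm at most $C_N\cE_g^{1/p}$ in $X$. Thus \eqref{var} gives $\cE_g\leq C_N\nu(P)^{1/p'}\cE_g^{1/p}$, that is, $\cE_g\leq C_N\nu(P)$.

By Theorem \ref{Testing} the numbers $\theta_R$ are bounded. So the cubes with $N\ell(R)>\ell(P)$ contribute at most $C_N\nu(P)$ to $\cE_b$. Any other bad cube $R$ lies in a cube $S\in\cD(P)$ with $\ell(S)=N\ell(R)$, and $\theta_R\leq2C_1N^{d-1}\mu(5S)\ell(S)^{-d}$. These cubes contribute at most
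\begin{align*}
 CN^{(d-1)(p'-1)}\sum_S\mu(S)\big(\mu(5S)\ell(S)^{-d}\big)^{p'-1}\leq C'N^{(d-1)(p'-1)}\cE.
\end{align*}
Since $d<1$ and $\cE<\infty$, this term can be absorbed if $N$ is large.
\end{proof}

\section{Key theorems}

\subsection{Diffeomorphisms}
\begin{Definition}
A homeomorphism $\varphi$ of $\re$ with inverse $\psi$ \emph{preserves} $X$ if $\nn{u\circ\varphi}{X}+\nn{u\circ\psi}{X}\lesssim\nn{u}{X}$ for all $u\in C_0^\infty$.
\end{Definition}

If $\varphi$ is bi-Lipschitz, then $D_\varphi$ is continuous on $L_p$, and such estimates extend to all $u\in X$. So in this case the definition says that $D_\varphi$ is an isomorphism of $X$. The next lemma uses a familiar blow-up argument, compare \cite{HK}; for related results see \cite{Vod}.

\begin{Lemma}\label{Rigid}
If $sp\neq n$ and $\varphi$ preserves $X$, then $\varphi$ is bi-Lipschitz.
\end{Lemma}
\begin{proof}
Composing with cut-off coordinate functions shows that $\varphi\in W^{1,\mathrm{loc}}_p$. Let $\varphi$ have an approximate differential $A\neq0$ at $x$. Fix $\eta\in C_0^\infty(\{|y|<\frac12\})$ with $\eta(0)=1$. For $r\leq1$ the function $u_r=\eta((\cdot-\varphi(x))/r)$ has norm $\lesssim r^{n/p-s}$ in $X$. The functions $f_r(w)=u_r(\varphi(x+rw))$ converge to $\eta\circ A$ locally in measure as $r\to0$.

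Let $m>s$ be an integer. Since $X\hookrightarrow B^s_{p,\infty}$, the $m$-th difference of $f_r$ with step $h$ has $L_p$-norm $\lesssim|h|^s$. By Fatou's lemma the same is true for $\eta\circ A$. Choose $h$ with $|Ah|=1$ and $|h|\sim|A|^{-1}$. The translates in the difference then have disjoint supports, so $\|\eta\circ A\|_p\lesssim|A|^{-s}$. Hence $A$ is invertible and $|A|^{sp}\lesssim|\det A|$.

Outside a set of arbitrarily small measure, $\varphi$ coincides with a $C^1$-map. By the inverse function theorem, for almost every such $x$ the map $\psi$ has the approximate differential $A^{-1}$ at $\varphi(x)$. So also $|A^{-1}|^{sp}\lesssim|\det A|^{-1}$. The two estimates give $|A||A^{-1}|\lesssim1$, hence $|\det A|\sim|A|^n$, and then $|A|^{sp-n}\sim1$. Thus $\nabla\varphi$ is bounded. By symmetry so is $\nabla\psi$.
\end{proof}

\begin{Definition}
Let $\varphi$ be bi-Lipschitz with $\sD^s\varphi\in L_p^{\mathrm{loc}}$. By $B_\varphi$ we denote any matrix weight with
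\begin{align*}
 |B_\varphi(\varphi(x))\,e|\sim\sD^s(e\cdot\varphi)(x)\qquad\text{for all }e\in\re\text{ and almost all }x.
\end{align*}
\end{Definition}
Such a weight exists. Indeed $o_0(e\cdot\varphi,x)\gtrsim|e|$, so the right side is a norm in $e$, and we can use its John ellipsoid, which depends continuously on the norm. The measure $\nu_{B_\varphi}$ is comparable to the image of $(\sD^s\varphi)^p\,dx$ under $\varphi$.

The following pointwise chain rule is in the spirit of Alinhac's paracomposition \cite{Ali}.

\begin{Lemma}\label{Chain}
Let $\varphi$ be bi-Lipschitz, $u\in C_0^\infty$ and $x\in\re$. Put $y=\varphi(x)$ and $e=\nabla u(y)$. Then
\begin{align*}
 \sD^s(u\circ\varphi-e\cdot\varphi)(x)\lesssim\cM(u\circ\varphi)(x)+|\nabla u(y)|+\sD^su(y)+\sD^s\varphi(x)\,\sup_{i\geq0}2^io_i(u,y).
\end{align*}
\end{Lemma}
\begin{proof}
We use polynomials of degree $M$ on the right and of degree $M^2$ on the left. Choose $l\geq0$ with $\varphi(U_j(x))\subset U_{j-l}(y)$ for all $j$. The terms with $j\leq l$ are controlled by the first two summands.

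Let $j>l$. Let $\Pi$ be the minimizing polynomial for $u$ on $U_{j-l}(y)$, and $\pi$ the one for $\varphi$ on $U_j(x)$. As $\varphi$ is Lipschitz, $o_j(\varphi,x)\lesssim2^{-j}$ and $|\pi-y|\lesssim2^{-j}$ on $U_j(x)$. With $\tilde\Pi(z)=\Pi(z)-e\cdot z$ we have
\begin{align*}
 u\circ\varphi-e\cdot\varphi-\tilde\Pi\circ\pi=(u-\Pi)\circ\varphi+(\tilde\Pi\circ\varphi-\tilde\Pi\circ\pi).
\end{align*}
The polynomial $\tilde\Pi\circ\pi$ has degree at most $M^2$. Write $o_i=o_i(u,y)$. A change of variables, the mean value theorem and \eqref{tel2} give
\begin{align*}
 2^{js}o_j(u\circ\varphi-e\cdot\varphi,x)&\lesssim2^{js}o_{j-l}+2^{js}o_j(\varphi,x)\Big(\sum_{i\geq j-l}2^io_i+\sup_{i\geq0}2^io_i\Big)\\
 &\lesssim\sum_{i\geq j-l}2^{(j-i)\sigma}2^{is}o_i+2^{js}o_j(\varphi,x)\sup_{i\geq0}2^io_i.
\end{align*}
Now take the $\ell_q$-norm and use $\sigma>0$.
\end{proof}

\begin{Theorem}\label{Main}
Let $s>1$ and $1<p,q<\infty$.

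(i) For a bi-Lipschitz map $\varphi$ of $\re$ the following are equivalent.
\begin{itemize}
\item[(a)] $D_\varphi$ is bounded on $F^s_{p,q}(\re)$.
\item[(b)] $\sD^s\varphi\in L_p^{\mathrm{loc}}$, and $B_\varphi$ satisfies \eqref{TI}.
\item[(c)] $(\sD^s\varphi)^p\,dx$ satisfies $(H_2)$, and $B_\varphi$ satisfies $(T)$.
\end{itemize}

(ii) Let $sp\neq n$. A homeomorphism $\varphi$ of $\re$ preserves $F^s_{p,q}(\re)$ if and only if it is bi-Lipschitz and both $\varphi$ and $\varphi^{-1}$ satisfy (c).
\end{Theorem}
\begin{proof}
By Theorem \ref{Testing} and Lemma \ref{Hardy}, (b) and (c) are equivalent, and they imply $(H_\infty)$ for $\nu_{B_\varphi}$.

We show that (a) implies $\sD^s\varphi\in L_p^{\mathrm{loc}}$ and $(H_\infty)$ as well. Let $\ell(R)=2^{-j}$. Take $u_R$ from \eqref{bump} with $\chi=1$ on a ball so large that $u_R\circ\varphi-\varphi_i$ is constant on $U_j(x)$ for all $x\in\psi(R)$. For the scales $k<j$ we use $o_k(\varphi,x)\lesssim2^{-k}$. This gives
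\begin{align}\label{growth}
 \sD^s\varphi_i\leq\sD^s(u_R\circ\varphi)+C\ell(R)^{-\sigma}\qquad\text{on }\psi(R).
\end{align}
Since $\nn{u_R}{X}\lesssim\ell(R)^{d/p}$, we get $\int_{\psi(R)}(\sD^s\varphi)^p\lesssim\ell(R)^d$.

So we may assume $(H_\infty)$. By \eqref{max} and \eqref{osc}, the right side in Lemma \ref{Chain} has $L_p$-norm $\lesssim\nn{u}{X}$. As $f\mapsto\sD^sf(x)$ is subadditive, it follows that
\begin{align*}
 \|\sD^s(u\circ\varphi)\|_p+\nn{u}{X}\sim\|B_\varphi\nabla u\|_p+\nn{u}{X},\qquad u\in C_0^\infty.
\end{align*}
By \eqref{osc}, (a) and (b) are equivalent. Part (ii) follows from (i) and Lemma \ref{Rigid}.
\end{proof}

\begin{Remark}
For $H^s=F^s_{2,2}$ put $W=B_\varphi^2$. Then (c) reads
\begin{align*}
 \int_P\tr W\leq C\,\ell(P)^{n+2-2s},\qquad\nn{\dv(1_PWe)}{H^{-s}}^2\leq C\int_Pe\cdot We
\end{align*}
for all $e\in\re$ and all cubes with $\ell(P)\leq3$. For a $\rho$-diffeomorphism in the sense of \cite{Sch} with $\rho>s$, the weight $B_\varphi$ is bounded, so (b) holds trivially for all $p$ and $q$.
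\end{Remark}

\subsection{Pointwise multipliers}
We first express \eqref{mult} in our terms. This is a variant of the descriptions of multipliers by Maz'ya and Shaposhnikova \cite{MS} and Sickel \cite{Sic}.

\begin{Lemma}\label{Mult}
A Lipschitz map $\varphi$ satisfies \eqref{mult} if and only if $(\sD^s\varphi)^p\,dx$ satisfies $(H_1)$.
\end{Lemma}
\begin{proof}
Let $m=\partial_i\varphi_k\in L_\infty$ and $f\in C_0^\infty$.

Suppose that $m$ is a multiplier. Multiplying it by cut-off functions and arguing as in \eqref{growth}, we see that $(\sD^\sigma m)^p\,dx$ satisfies $(H_\infty)$. Let $\pi$ and $\Pi$ be the minimizing polynomials for $m$ and $f$ on $U_j(x)$. Then
\begin{align*}
 mf-f(x)m-\pi\,(\Pi-f(x))=m\,(f-\Pi)+(m-\pi)(\Pi-f(x)).
\end{align*}
Using \eqref{tel2} with $k=0$ and $o_j(m,x)\lesssim1$, we obtain as in Lemma \ref{Chain}
\begin{align*}
 |f(x)|\,\sD^\sigma m(x)\lesssim\sD^\sigma(mf)(x)+\sD^\sigma f(x)+\sD^\sigma m(x)\sup_{j\geq0}o_j(f,x).
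\end{align*}
By \eqref{max}, $\|f\,\sD^\sigma m\|_p\lesssim\nn{f}{F^\sigma_{p,q}}$. Taking for $f$ sums of nonnegative atoms, we get \eqref{Ha} with $a=1$ for $(\sD^\sigma m)^p\,dx$. Poincar\'e's inequality, applied to $\varphi$ minus an averaged Taylor polynomial, gives $\sD^s\varphi\lesssim1+\sD^\sigma\nabla\varphi$. Since Lebesgue measure satisfies $(H_1)$, so does $(\sD^s\varphi)^p\,dx$.

Conversely, assume $(H_1)$. Let $\pi_j$ be the minimizing polynomial for $\varphi$ on $U_j(x)$, $j\geq1$. For every integer $l\leq j$, the mean of $|\varphi-\pi_j|$ over $U_l(x)$ is $\lesssim2^{(j-l)(M+n)}o_l(\varphi,x)$. The kernel of $\Delta_j\partial_i$ decreases rapidly and annihilates polynomials. Therefore
\begin{align*}
 2^{j\sigma}|\Delta_jm(x)|\lesssim\sum_{l\leq j}2^{l-j}\,2^{ls}o_l(\varphi,x).
\end{align*}
As $o_l(\varphi,x)\lesssim2^{-l}$ for $l<0$, this gives $(\sum_j|2^{j\sigma}\Delta_jm|^q)^{1/q}\lesssim1+\sD^s\varphi$. Now write $mf=\sum_j(S_jm\,\Delta_jf+\Delta_jm\,S_{j-1}f)$. With $\lambda$ from (F2) we have $|S_{j-1}f|\leq\sum_R\lambda_R1_R$. So (F3) and \eqref{Ha} give $\nn{mf}{F^\sigma_{p,q}}\lesssim\nn{f}{F^\sigma_{p,q}}$.
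\end{proof}

\begin{Lemma}\label{Inverse}
If $\varphi$ is bi-Lipschitz with inverse $\psi$, then $\sD^s\psi(\varphi(x))\lesssim1+\sD^s\varphi(x)$.
\end{Lemma}
\begin{proof}
Let $x=\varphi(x)=0$, and let $M$ be the integer part of $s$. Choose the least $j_0\geq0$ with $\sD^s\varphi(0)\leq2^{j_0\sigma}$. The terms of $\sD^s\psi(0)$ with $j\leq j_0$ contribute $\lesssim2^{j_0\sigma}$, because $\psi$ is Lipschitz. After replacing $\varphi$ by $2^{j_0}\varphi(2^{-j_0}\cdot)$, it therefore suffices to show that $\sD^s\varphi(0)\lesssim1$ implies $\sD^s\psi(0)\lesssim1$.

Let $\pi_j$ be the minimizing polynomial for $\varphi$ on $U_j(0)$. By \eqref{tel1} its coefficients are $O(j)$. So the mean distance of $\varphi$ from the affine part of $\pi_j$ on $U_j(0)$ is $O(2^{-js}+j2^{-2j})=o(2^{-j})$. The lower Lipschitz bound for $\varphi$ then shows that $|\nabla\pi_j(0)^{-1}|\lesssim1$ for all $j$ beyond a fixed index.

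Let $\rho_j$ be the Taylor polynomial of degree $M$, at $\pi_j(0)$, of the local inverse of $\pi_j$. Its coefficients are $O(j^C)$. Hence $|\nabla\rho_j|\lesssim1$ on $cU_j(0)$ for fixed $c$, and $|\rho_j(\pi_j(z))-z|\lesssim j^C2^{-j(M+1)}$ on $U_j(0)$. It follows that
\begin{align*}
 |\psi(\varphi(z))-\rho_j(\varphi(z))|\lesssim j^C2^{-j(M+1)}+|\varphi(z)-\pi_j(z)|,\qquad z\in U_j(0).
\end{align*}
For a fixed $l$ we have $U_{j+l}(0)\subset\varphi(U_j(0))$. Thus $o_{j+l}(\psi,0)\lesssim j^C2^{-j(M+1)}+o_j(\varphi,0)$. This suffices, since $M+1>s$.
\end{proof}

\begin{Theorem}\label{Sharp}
Let $s>1$ and $1<p,q<\infty$.

(i) Every bi-Lipschitz map with \eqref{mult} preserves $F^s_{p,q}(\re)$.

(ii) Let $s>1+\frac{n-1}p$. If $\varphi$ is bi-Lipschitz and $D_\varphi$ is bounded on $F^s_{p,q}(\re)$, then \eqref{mult} holds. A homeomorphism preserves $F^s_{p,q}(\re)$ if and only if it is bi-Lipschitz and satisfies \eqref{mult}.

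(iii) Let $s\leq1+\frac{n-1}p$. There is a compactly supported $h\in C^1(\R^{n-1})$ such that the shear $\varphi(x_1,x')=(x_1+h(x'),x')$ preserves $F^s_{p,q}(\re)$ and violates \eqref{mult}.
\end{Theorem}
\begin{proof}
(i) By Lemmas \ref{Mult}, \ref{Inverse} and \ref{Hardy}, both $\nu_{B_\varphi}$ and $\nu_{B_\psi}$ satisfy $(H_1)$. By (F2) we have $|\nabla u|\leq\sum\lambda_R1_R$ with $\nn{\lambda}{f^\sigma_{p,q}}\lesssim\nn{u}{X}$. So \eqref{TI} holds for both weights, and Theorem \ref{Main} applies.

(ii) Here $d<1$. The first assertion follows from Theorems \ref{Main} and \ref{Mono} together with Lemmas \ref{Hardy} and \ref{Mult}. Since $sp>n$, the second follows from the first, from (i) and from Lemma \ref{Rigid}.

(iii) Here $0\leq d-1<n-1$. Starting from $[0,1)^{n-1}$, we construct nested families $\mathcal C_j$ of dyadic cubes in $\R^{n-1}$ with side length $2^{-j}$. In each step we keep either all children of every cube or one child of every cube, in such a way that $\#\mathcal C_j\sim2^{j(d-1)}$. Then each cube of $\mathcal C_i$ contains $\sim2^{(j-i)(d-1)}$ cubes of $\mathcal C_j$.

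Take $0\neq\eta\in C_0^\infty((-\frac12,\frac12)^{n-1})$ and a number $\beta$ with $\max(0,\frac12-\frac1p)<\beta<1-\frac1p$. With $x'_Q$ the centre of $Q$, put
\begin{align*}
 h_j(x')=2^{-j}\sum_{Q\in\mathcal C_j}\eta(2^j(x'-x'_Q)),\qquad h=\sum_{j=1,2,4,8,\dots}j^{-\beta}h_j.
\end{align*}
The series converges in $C^1$. We regard these functions as functions on $\re$ and put $\nu=(1+\sD^sh)^p\,dx$. This measure is invariant under translations in $x_1$.

\emph{The measure $\nu$ satisfies $(H_2)$.} For $\ell(R)=2^{-i}$ we claim that
\begin{align*}
 \nn{\sD^sh_j}{L_p(R)}\lesssim\ell(R)^{d/p}\min(1,2^{(j-i)\sigma}).
\end{align*}
For $i>j$ this follows from $\sD^sh_j\lesssim2^{j\sigma}$. Let $i\leq j$. On $3R$ the function $h_j$ coincides with a sum of $O(2^{(j-i)d})$ atoms for cubes of side length $2^{-j}$, with coefficients $O(2^{-j})$. This sum has norm $\lesssim2^{-id/p}$ in $X$. The scales larger than $\ell(R)$ are handled by the Lipschitz bound, as in \eqref{growth}. This proves the claim.

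Summing over $j$ we get $\theta_R\lesssim(1+i)^{-\beta p}$. This gives $(H_2)$, because $2\beta p/(p-2)>1$ if $p>2$.

\emph{The shear preserves $X$.} Apply Lemma \ref{Atoms} to $\nu$. By the invariance of $\nu$ we have $\int\partial_1b_F\,d\nu=0$, so the first component of each $\xi_F$ vanishes. Thus \eqref{split}, (F1) and Fatou's lemma give $\nn{\partial_1u}{L_p(\nu)}\lesssim\nn{u}{X}$. Since $\sD^s(e\cdot\varphi)\lesssim|e|+|e_1|\,\sD^sh$, and $\varphi$ does not change $x'$, the weight $B_\varphi$ satisfies \eqref{TI}. The same holds for $\varphi^{-1}$, which is the shear with $-h$. By Theorem \ref{Main}, $\varphi$ preserves $X$.

\emph{Condition \eqref{mult} fails.} Let $j$ be a large power of $2$, and let $G_j$ be the union of the sets $[0,1)\times Q$, $Q\in\mathcal C_j$. For $x\in G_j$ we have $o_{j-i_0}(h_j,x)\gtrsim2^{-j}$, since $\eta$ is not a polynomial on the unit cube. The other terms of $h$ have indices at most $j/2$ or at least $2j$, and together they change this oscillation by $O(2^{-3j/2})$. Hence $\sD^s\varphi\gtrsim j^{-\beta}2^{j\sigma}$ on $G_j$, while $|G_j|\sim2^{-j\sigma p}$.

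Put $\lambda_R=1$ if $R\subset[0,1)^n$ projects onto a cube of $\mathcal C_i$ with $1\leq i\leq j$, and $\lambda_R=0$ otherwise. Then
\begin{align*}
 \sum_R\ell(R)^d\lambda_R^p\sim j,\qquad\int\Big(\sum_R\lambda_R1_R\Big)^p(\sD^s\varphi)^p\,dx\gtrsim j^{p(1-\beta)}.
\end{align*}
Since $p(1-\beta)>1$, Lemma \ref{Hardy} with $q=p$ shows that $(H_1)$ fails. By Lemma \ref{Mult}, so does \eqref{mult}.
\end{proof}

\begin{Remark}
For $sp=n$, Theorem \ref{Main}(i) remains valid, but the proof of Lemma \ref{Rigid} bounds only the distortion of $\varphi$. We do not treat maps which fail to be bi-Lipschitz in this case. Nor do we treat $s\leq1$ or the spaces $B^s_{p,q}$ with $p\neq q$.
\end{Remark}

\end{document}
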